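\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\mathop{\mbox{\Large$\ast$}}}

\begin{document}
\title{\bf Explicit Spectral Measures for the Almost Mathieu Operator in Exponential Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The almost Mathieu operator $(H_{\lambda,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+2\lambda\cos2\pi(\theta+n\alpha)u_n$ is known to have purely singular continuous spectrum when $1<|\lambda|<e^{\beta(\alpha)}$. We compute the class of its spectral measure. For every irrational $\alpha$, every $|\lambda|>1$ and a.e.\ $\theta$, it is given, through the integrated density of states, by an explicit infinite convolution. There is one factor of Bessel type for each exponentially good rational approximation of $\alpha$. This determines the operator up to unitary equivalence. We deduce that, on a set of phases of full measure, two spectral measures are mutually singular unless the phases differ by a shift or a reflection.
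\end{abstract}

\section{Introduction}
This paper concerns the almost Mathieu operator (AMO), which acts on $\ell^2(\Z)$ by
\begin{equation}
(H_{\lambda,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+2\lambda\cos2\pi(\theta+n\alpha)u_n .
\end{equation}
The frequency $\alpha$ is irrational and the phase $\theta$ lies in $\T=\R/\Z$. We take $\lambda>0$, since changing the sign of $\lambda$ amounts to adding $1/2$ to $\theta$. The operator comes from the theory of Bloch electrons in a magnetic field \cite{Har}, and it is the standard example in which arithmetic decides the spectral type.

Let $p_n/q_n$ be the convergents of $\alpha$, and put
\begin{equation}
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}\in[0,\infty].
\end{equation}
The frequencies with $\beta>0$ form the exponential regime. Avila and Jitomirskaya \cite{AJ} proved Anderson localization for a.e.\ $\theta$ when $\lambda>e^{16\beta/9}$, and Liu and Yuan \cite{LY} reached $\lambda>e^{3\beta/2}$. The conjectured threshold $e^\beta$ was obtained by Avila, You and Zhou \cite{AYZ}, who also showed that the spectrum is purely singular continuous for $1<\lambda<e^\beta$. Jitomirskaya and Liu \cite{JL1} proved localization above $e^\beta$ for explicit phases. Both types occur at $\lambda=e^\beta$ \cite{AJZ}. The threshold has recently been found for every phase \cite{JL2,CR}.

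These results name the spectral type. To know a self-adjoint operator up to unitary equivalence, one needs its multiplicity and the class of its spectral measure. For $\lambda<1$ and a.e.\ $\theta$, the class is that of Lebesgue measure on the spectrum $\Sigma$ \cite{AD}. For $\lambda>e^\beta$ and a.e.\ $\theta$, it is given by the eigenvalues $\mathcal E(\theta+k\alpha)$, $k\in\Z$, where
\begin{equation}
\mathcal E(x)=\min\{E\in\Sigma:\ N(E)\ge1-2\|x\|\}.
\end{equation}
Here $N$ is the integrated density of states and $\|x\|$ is the distance from $x$ to $\Z$. For $1<\lambda<e^\beta$, singular continuity is proved by excluding the other two types. There are results on the dimensions of the spectral measure \cite{JLa,S2,JZ}, but to our knowledge its class has not been identified. We identify it here.

Put
\begin{equation}
\Delta_n=q_n\alpha-p_n,\qquad h_n=q_n\Delta_n,\qquad \eta_n=\lambda^{-q_n},\qquad K_n=\eta_n^{1/4}/|h_n|,
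\end{equation}
and call $n$ \emph{resonant} if $q_{n+1}\ge\lambda^{q_n/2}$. For $0<t<1/2$, and $\eta$ small compared with $\sin^22\pi t$, let
\begin{equation}\label{f}
f_{\eta,t}(y)=\frac1{2\pi}\arccos(c-\eta\cos2\pi y)-t,\qquad S_{\eta,t}(y)=\int_0^yf_{\eta,t},
\end{equation}
where $c$ is chosen so that $f_{\eta,t}$ has mean zero. Extend both functions to be odd and $1$-periodic in $t$. With $e(x)=e^{2\pi ix}$, define
\begin{equation}\label{a}
a_n(j,t)=\int_0^1e\big(h_n^{-1}S_{\eta_n,t}(y)-jy\big)\,dy,\qquad j\in\Z.
\end{equation}
These numbers are real, because $S_{\eta,t}$ is odd in $y$. Finally, let
\begin{equation}\label{sigman}
\sigma_{n,\theta}=\frac1{Z_n(\theta)}\sum_{|j|\le K_n}a_n(j,\,q_n\theta-jh_n)^2\,\delta_{-j\Delta_n},
\end{equation}
where $Z_n(\theta)$ makes the total mass one.

\begin{theorem}[\textbf{Main Theorem}]\label{main}
Let $\alpha$ be irrational and $\lambda>1$. For a.e.\ $\theta$, the measure $\sigma_{n,\theta}$ is defined for all resonant $n$ beyond some $n_0$, and $H_{\lambda,\alpha,\theta}$ is unitarily equivalent to multiplication by $E$ on $L^2(\R,m)$, where $m$ is the image under $\mathcal E$ of
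\begin{equation}\label{formula}
\Big(\sum_{k\in\Z}2^{-|k|}\delta_{\theta+k\alpha}\Big)*\conv_{n\ge n_0\ \mathrm{resonant}}\sigma_{n,\theta}.
\end{equation}
\end{theorem}

The class of (\ref{formula}) does not depend on $n_0$. The theorem says that the eigenvalues $\mathcal E(\theta+k\alpha)$ are replaced by the energies $\mathcal E(\theta+k\alpha-\sum_nj_n\Delta_n)$, where the digits $j_n$ are independent and have explicit laws. For $\lambda>e^{\beta/2}$ these laws can be taken to be
\begin{equation}\label{r}
\operatorname{Prob}(j_n=j)=J_j(r_n)^2,\qquad r_n=\frac{\lambda^{-q_n}}{2\pi q_n\Delta_n\sin2\pi q_n\theta},
\end{equation}
with $J_j$ the Bessel function (Corollary \ref{bessel}). This is the spectral measure of a Wannier--Stark ladder.

The formula lets us compare different operators. Deift and Simon \cite{DS} showed that the spectral measures are mutually singular for almost every \emph{pair} of phases. This does not say which phases give the same spectral measure as a given one. The next theorem answers that question on a set of full measure. We write $\mu_{\lambda,\theta}$ for a maximal spectral measure of $H_{\lambda,\alpha,\theta}$, and $N_\lambda$ for $N$.

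\begin{theorem}\label{rigid}
Let $\alpha$ be irrational. For each $\lambda>1$ there is a set $\Theta_\lambda\subset\T$ of full measure such that the following hold.
\begin{enumerate}
\item[(i)] If $\theta,\theta'\in\Theta_\lambda$ and $\theta'\notin\pm\theta+\alpha\Z$, then $\mu_{\lambda,\theta}\perp\mu_{\lambda,\theta'}$. Thus, for phases in $\Theta_\lambda$, the two operators are unitarily equivalent if and only if $\theta'\in\pm\theta+\alpha\Z$.
\item[(ii)] If $1<\lambda<e^\beta$, $\lambda'>\lambda$, $\theta\in\Theta_\lambda$ and $\theta'\in\Theta_{\lambda'}$, then $(N_\lambda)_*\mu_{\lambda,\theta}\perp(N_{\lambda'})_*\mu_{\lambda',\theta'}$.
\end{enumerate}
\end{theorem}

Above $e^\beta$, the class of $(N_\lambda)_*\mu_{\lambda,\theta}$ does not depend on $\lambda$. By (ii), below $e^\beta$ it changes with every change of the coupling.

The results have two limitations. The exceptional set of phases is null but not explicit, so they say nothing about singular continuous spectrum caused by phase resonances. They also do not cover $\lambda=1$.

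We now describe the method and its sources. Avila, You and Zhou \cite{AYZ} derive point spectrum from reducibility of the dual cocycle; see also \cite{JK}. They conjugate the cocycle to rotations by an angle $\phi(x)$, and then remove the variable part of $\phi$ by solving a cohomological equation. The first step works for all frequencies \cite{AFK}, while the second fails for $\lambda<e^\beta$. We compute the obstruction. Chambers' formula determines the resonant Fourier coefficients of $\phi$ with an error exponentially smaller than their small divisors, and so it determines $\phi$ up to a coboundary.

The comparison with rational frequencies through Chambers' formula goes back to Last \cite{La} and Avila--Damanik \cite{AD}. The purity law for weighted shifts, and the study of their spectra through infinite products of coboundaries, belong to the theory of Helson and Parry \cite{He,HP}. A related hierarchical picture was described for the Maryland model by Prange, Grempel and Fishman \cite{PGF}.

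The plan is as follows. In \S2 we estimate the coefficients (\ref{a}) and state the known results that we use. In \S3 we fix the energy and find the distribution of the phase. In \S4 we exchange the two variables and prove the Main Theorem. In \S5 we prove Theorem \ref{rigid}.

\section{Preliminaries and known results}
Fix $\alpha$ and $\lambda>1$, and write $H_\theta=H_{\lambda,\alpha,\theta}$. Let $\be_k$ be the standard basis of $\ell^2(\Z)$, let $\mu^k_\theta$ be the spectral measure of $\be_k$, and put $\mu_\theta=\sum_k2^{-|k|}\mu_\theta^k$. Put also
\[
\rho(E)=\tfrac12(1-N(E)).
\]
Since $N$ is continuous, $\rho$ maps $dN$ to the uniform distribution on $[0,1/2]$.

We write $m\sim m'$ for measures with the same null sets. For probability measures let $\dist(m,m')=\sup_X|m(X)-m'(X)|$. An upper bound on this distance passes to weak limits. For a finite measure $m$ on $\T$, let $\check m$ be its reflection and
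\[
m^\#=\sum_k2^{-|k|}\delta_{k\alpha}*m .
\]
Call a Borel set $X$ \emph{invariant} if $X+\alpha=X$. We have $m^\#(X)=0$ exactly when $m(X+\alpha\Z)=0$. Hence $m^\#\sim m'^\#$ if and only if $m$ and $m'$ have the same invariant null sets. In particular, convolving $m$ with a probability measure on $\alpha\Z$ does not change the class of $m^\#$.

We use the standard bounds
\begin{equation}\label{cf}
\frac1{2q_{n+1}}\le|\Delta_n|\le\frac1{q_{n+1}},\qquad \|k\alpha\|\ge|\Delta_n|\quad\text{for }0<|k|<q_{n+1}.
\end{equation}
Since $\sum1/q_n<\infty$, the set
\begin{equation}
\mathscr R=\{x\in\T:\ |\sin2\pi q_nx|<1/q_n\text{ for infinitely many }n\}
\end{equation}
has measure zero.

\begin{lemma}\label{lf}
Let $\eta>0$ be sufficiently small, and let $s=\sin2\pi t$ satisfy $|s|\ge\eta^{1/20}$. Then $f=f_{\eta,t}$ is well defined. It is holomorphic, with $|f|\le\eta^{1/3}$, on the strip $e^{2\pi|\Im y|}\le\eta^{-1/2}$. On $|\Im y|\le1$, with absolute constants,
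\begin{equation}\label{S}
S_{\eta,t}(y)=\frac{\eta\sin2\pi y}{4\pi^2s}+O\Big(\frac{\eta^2}{|s|^3}\Big),\qquad \partial_tS_{\eta,t}(y)=O\Big(\frac\eta{s^2}\Big).
\end{equation}
In particular $|S_{\eta,t}|+|\partial_tS_{\eta,t}|\le C\eta^{9/10}$ there.
\end{lemma}
\begin{proof}
The map $u\mapsto\cos2\pi t-\cos2\pi(t+u)=2\pi su+O(u^2)$ has a holomorphic inverse
\[
\Psi(z)=\frac z{2\pi s}+O(|z|^2/|s|^3),\qquad |z|\le s^2/C,
\]
which is real and strictly monotone for real $z$. Thus $f(y)=\Psi(\eta\cos2\pi y-\gamma)$, where $\gamma\in[-\eta,\eta]$ is the unique number giving mean zero. This proves the first assertions. Integrating the expansion of $\Psi$ gives $\gamma=O(\eta^2/s^2)$, and the first estimate in (\ref{S}) follows.

Differentiate $\cos2\pi(t+f)=c-\eta\cos2\pi y$ in $t$. We find that $(1+\partial_tf)\sin2\pi(t+f)$ does not depend on $y$. On $|\Im y|\le1$ the sine equals $s(1+O(\eta/s^2))$, and $\partial_tf$ has mean zero. Hence $\partial_tf=O(\eta/s^2)$, which gives the second estimate.
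\end{proof}

Let $\cN$ be the set of resonant indices, with finitely many removed so that $\eta_n$ is small for all $n\in\cN$ and $\sum_{n\in\cN}\eta_n^{1/4}\le1/100$. Sums, products and convolutions over $n$ or $l$ run over $\cN$ unless stated otherwise. We have $K_lq_l\le2\eta_l^{1/4}q_{l+1}$ and $K_l|\Delta_l|=\eta_l^{1/4}/q_l$. So, for $n\in\cN$,
\begin{equation}\label{lac}
\sum_{l<n}K_lq_l\le\frac{q_n}{50},\qquad \sum_{l>n}K_l|\Delta_l|\le\frac{|\Delta_n|}{50}.
\end{equation}
Since $q_{n+1}\ge\eta_n^{-1/2}$ on $\cN$, we may also assume that
\[
|h_n|\le\eta_n^{9/20},\qquad K_n\ge\eta_n^{-1/5},\qquad \sum_{l\ge n}\eta_l^{1/20}\le2\eta_n^{1/20}.
\]
Call $x\in\T$ \emph{$n$-regular} if $|\sin2\pi q_nx|\ge2\eta_n^{1/20}$. Lemma \ref{lf} then applies to every $t$ within $3\eta_n^{1/4}$ of $q_nx$. A point outside $\mathscr R$ is $n$-regular for all large $n$. When a single scale is considered, we drop the index $n$.

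\begin{lemma}\label{la}
Let $n\in\cN$, and let $s=\sin2\pi t$ satisfy $|s|\ge\eta^{1/20}$. Then
\begin{equation}\label{a1}
\sum_ja(j,t)^2=1,\qquad \sum_{|j|>K}|a(j,t)|\le\eta,\qquad \|\partial_ta(\cdot,t)\|_{\ell^2}\le\frac{C\eta}{s^2|h|}.
\end{equation}
If $\theta$ is $n$-regular, then
\begin{equation}\label{Z}
Z_n(\theta)\le1+C\eta^{9/10}.
\end{equation}
\end{lemma}
\begin{proof}
The first and third statements in (\ref{a1}) follow from Parseval's identity and (\ref{S}). Moving the contour in (\ref{a}) to $\Im y=\pm1$ gives, for $|j|>K$,
\[
|a(j,t)|\le\exp\big(C\eta^{9/10}/|h|-2\pi|j|\big)\le e^{-\pi|j|}.
\]
This gives the second statement, as $K\ge\eta^{-1/5}$.

For (\ref{Z}), put $u_j(y)=e(h^{-1}S_{\eta,q\theta-jh}(y)-jy)$ for $|j|\le K$. Then $Z_n(\theta)=\sum_j|\langle1,u_j\rangle|^2$ in $L^2(\T)$. If $k=j-j'\neq0$, then
\[
\overline{u_{j'}(y)}\,u_j(y)=e\big(-ky-kV(y)\big),
\]
where $V$ is an average of $\partial_tS_{\eta,t}$ over an interval of $t$. So $|V|\le C\eta^{9/10}$ on $|\Im y|\le1$. Subtracting $e(-ky)$ and moving the contour, we get
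\[
|\langle u_{j'},u_j\rangle|\le e^{-2\pi|k|}\big(e^{C|k|\eta^{9/10}}-1\big)\le C\eta^{9/10}e^{-\pi|k|}.
\]
The Gram matrix of the unit vectors $u_j$ therefore has norm at most $1+C\eta^{9/10}$, and (\ref{Z}) follows.
\end{proof}

We complete (\ref{sigman}) by setting $\sigma_{n,\theta}=\delta_0$ if $\theta$ is not $n$-regular or if $Z_n(\theta)=0$. Lemma \ref{limit} below, whose proof uses only the two lemmas above, shows that for $\theta\notin\mathscr R$ this happens for finitely many $n$ at most. For $\rho\in\T$ put
\[
\nu_{n,\rho}=\sum_{j\in\Z}a_n(j,q_n\rho)^2\,\delta_{j\Delta_n}
\]
if $\rho$ is $n$-regular, and $\nu_{n,\rho}=\delta_0$ otherwise. Define
\begin{equation}
\sigma_\theta=\delta_\theta*\conv_n\sigma_{n,\theta},\qquad \nu_\rho=\delta_\rho*\conv_n\nu_{n,\rho}.
\end{equation}
These are the laws of $\theta-\sum j_n\Delta_n$ and $\rho+\sum j_n\Delta_n$, with independent digits $j_n$. In both cases $|j_n|\le K_n$ for all large $n$, almost surely, so the series converge. Since $a_n(j,-t)=a_n(-j,t)$,
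\begin{equation}\label{sym}
\sigma_{-\theta}=\check\sigma_\theta,\qquad \nu_{-\rho}=\check\nu_\rho.
\end{equation}
We prove the Main Theorem in the following form.

\begin{theorem}\label{precise}
For a.e.\ $\theta$, the image of $\mu_\theta$ under $E\mapsto\rho(E)$ is equivalent to the image of $\sigma_\theta^\#$ under $x\mapsto\|x\|$.
\end{theorem}

This implies Theorem \ref{main}. Indeed, $\mathcal E(\rho(E))=E$ for all $E\in\Sigma$ outside a countable set. That set is null for $dN=\int\mu^k_\theta\,d\theta$, hence for $\mu_\theta$ with a.e.\ $\theta$. So $\mu_\theta\sim\mathcal E_*\sigma^\#_\theta$. Moreover, the Lyapunov exponent is positive, so $H_\theta$ has no absolutely continuous spectrum for a.e.\ $\theta$. Its spectrum is then simple by the Kac--Gilbert theorem \cite{S1}.

We turn to the known results. The dual operator is $\hat H_x=\lambda H_{1/\lambda,\alpha,x}$. Its transfer matrices are
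\[
A(x)=\begin{pmatrix}(E-2\cos2\pi x)/\lambda&-1\\1&0\end{pmatrix},\qquad A_k(x)=A(x+(k-1)\alpha)\cdots A(x).
\]
Let $R_u$ be the rotation by the angle $2\pi u$.

\begin{lemma}[Aubry duality, see \cite{GJLS}]\label{dual}
For continuous $\varphi$ and $k\in\Z$,
\[
\int_\T e(k\theta)\langle\be_0,\varphi(H_\theta)\be_0\rangle\,d\theta=\int_\T\langle\be_k,\varphi(\hat H_x)\be_0\rangle\,dx.
\]
In particular, $N$ is also the integrated density of states of $\hat H_x$.
\end{lemma}

\begin{theorem}[\cite{BJ,AD,AFK}]\label{known}
The measure $dN$ is absolutely continuous, and $\hat H_x$ has purely absolutely continuous spectrum for a.e.\ $x$. For a.e.\ $E\in\Sigma$ there are real analytic maps $B:\T\to SL(2,\R)$ and $\phi:\T\to\R$ such that
\begin{equation}\label{rot}
B(x+\alpha)A(x)B(x)^{-1}=R_{\phi(x)},\qquad \int_\T\phi=\rho(E).
\end{equation}
\end{theorem}

The first sentence is proved in \cite{AD}. The Lyapunov exponent of $A$ vanishes on $\Sigma$ \cite{BJ}. By \cite{AFK}, for every irrational $\alpha$, the cocycle is analytically conjugate to rotations at a.e.\ energy with zero exponent. Multiplying the conjugacy by a suitable $R_{kx/2}$ makes it homotopic to a constant in $SL(2,\R)$. The mean of $\phi$ is then the fibered rotation number, which equals $\rho(E)$ modulo one.

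\begin{lemma}[Chambers' formula \cite{Ch}]\label{ch}
If $p,q$ are coprime, the trace of $A(x+(q-1)p/q)\cdots A(x+p/q)A(x)$ equals $2c-2\lambda^{-q}\cos2\pi qx$, with $c$ independent of $x$.
\end{lemma}

For continuous $\phi:\T\to\R$, define the unitary operator
\[
(W_\phi g)(x)=e(\phi(x))\,g(x+\alpha)\quad\text{on }L^2(\T).
\]
We regard its spectral measures as measures on $\T$, through $\theta\mapsto e(\theta)$. If $\phi'-\phi=u(\cdot+\alpha)-u$ with $u$ real, then $W_{\phi'}=e(-u)W_\phi\,e(u)$.

\begin{lemma}[Purity law, see \cite{He}]\label{pure}
The spectral projection of $W_\phi$ onto an invariant set is $0$ or the identity.
\end{lemma}
\begin{proof}
Conjugation by multiplication by $e(x)$ turns $W_\phi$ into $e(\alpha)W_\phi$. So the projection commutes with this multiplication, and it is therefore multiplication by an indicator function. As it also commutes with $W_\phi$, the indicator is invariant under the rotation, hence constant.
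\end{proof}

\section{Spectral type at a fixed energy}
Disintegrate the measure $d\theta\,\mu^0_\theta(dE)$ as $m_E(d\theta)\,dN(E)$, where each $m_E$ is a probability measure on $\T$. Since $\mu_\theta^k=\mu^0_{\theta+k\alpha}$,
\begin{equation}\label{dis}
d\theta\,\mu_\theta(dE)=m_E^\#(d\theta)\,dN(E).
\end{equation}
The aim of this section is the following result.

\begin{theorem}\label{fixedE}
For $dN$-a.e.\ $E$ we have $m_E^\#\sim\nu_\rho^\#+\nu_{-\rho}^\#$, where $\rho=\rho(E)$.
\end{theorem}

The proof has three steps. \textbf{Step 1} expresses $m_E$ through $W_\phi$, with $\phi$ as in (\ref{rot}). \textbf{Step 2} computes $\phi$ up to a coboundary. \textbf{Step 3} finds the spectral type of the resulting operator.

We may assume that (\ref{rot}) holds, that $\rho\notin\mathscr R$, and that $\sin2\pi q_n\rho$ does not tend to zero along the full sequence $q_n$. The last condition holds for a.e.\ $\rho$, since $\int_X\sin^22\pi q_n\rho\,d\rho\to|X|/2$ for every measurable $X$. Put $\phi_k(x)=\sum_{j=0}^{k-1}\phi(x+j\alpha)$, so that
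\begin{equation}\label{Ak}
A_k(x)=B(x+k\alpha)^{-1}R_{\phi_k(x)}B(x).
\end{equation}

\medskip\noindent\textbf{Step 1:} The measure $m_E$ comes from a weighted shift.

\begin{lemma}\label{step1}
For $dN$-a.e.\ $E$ we have $m_E=\frac12(m+\check m)$, where $m$ is the spectral measure of $W_\phi$ at some unit vector.
\end{lemma}
\begin{proof}
For a.e.\ $x$, let $M_{jk}(x,E)$ be the Lebesgue density of the spectral measure of $\hat H_x$ at the pair $\be_j,\be_k$. For a.e.\ $(x,E)$ this matrix is real and positive semidefinite, it solves the eigenvalue equation in each index, and $M_{jk}(x+\alpha,E)=M_{j+1,k+1}(x,E)$. Let $M(x)$ be its $2\times2$ block with indices $0,-1$. Then
\[
M(x+\alpha)=A(x)M(x)A(x)^T,\qquad M_{k0}=(A_kM)_{11}\quad(k\ge0).
\]
Hence $\tilde M=BMB^T$ satisfies $\tilde M(x+\alpha)=R_{\phi(x)}\tilde M(x)R_{\phi(x)}^T$. By ergodicity its trace is constant. Its traceless part is represented by a complex function $z$ with $z(x+\alpha)=e(2\phi(x))z(x)$, so $|z|$ is constant too.

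Suppose $z\neq0$. Then $e(2\phi_{q_n})=z(\cdot+q_n\alpha)/z\to1$ in measure. For $C^1$ functions, $\phi_{q_n}-q_n\rho\to0$ uniformly \cite{Her}. Therefore $\sin2\pi q_n\rho\to0$, which we have excluded. So $\tilde M=\kappa I$ for a constant $\kappa=\kappa(E)$.

Let $(b_1,b_2)$ be the first row of $B^{-1}$, and let $g=b_1-ib_2$. By (\ref{Ak}),
\[
M_{k0}(x,E)=\kappa\,\Re\big(\overline{g(x)}\,e(\phi_k(x))\,g(x+k\alpha)\big).
\]
By Lemma \ref{dual}, $dN=(\int M_{00}\,dx)\,dE$, and for $dN$-a.e.\ $E$ and all $k\ge0$,
\[
\int e(k\theta)\,m_E(d\theta)=\frac{\int M_{k0}\,dx}{\int M_{00}\,dx}=\frac{\Re\langle g,W_\phi^kg\rangle}{\langle g,g\rangle}.\qedhere
\]
\end{proof}

\medskip\noindent\textbf{Step 2:} The cohomology class of $\phi$. For all large $n$, resonant or not, put
\begin{equation}
\Phi_n(x)=h_n^{-1}S_{\eta_n,q_n\rho}(q_nx),\qquad \chi_n(x)=\Phi_n(x+\alpha)-\Phi_n(x).
\end{equation}
Then $q_n\chi_n(x)$ is the average of $f_{\eta_n,q_n\rho}$ between $q_nx$ and $q_nx+\Delta_n$. In particular $\|\chi_n\|_\infty\le\eta_n^{1/3}$.

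\begin{theorem}\label{step2}
For every large $n_0$ there is a continuous real function $u$ such that
\[
\phi=\rho+\sum_{n\in\cN,\ n\ge n_0}\chi_n+u(\cdot+\alpha)-u .
\]
\end{theorem}
\begin{proof}
Constants in this proof may depend on $E$. Choose $0<\varepsilon\le(\ln\lambda)/(4\pi)$ such that $B$ and $\phi$ are holomorphic and bounded on $|\Im x|\le2\varepsilon$. Then $|\hat\phi(k)|\le Ce^{-4\pi\varepsilon|k|}$. Let $\cN'$ be the set of all $n$ with $q_{n+1}\ge e^{\varepsilon q_n}$. It contains $\cN$.

Fix a large $n\in\cN'$, put $t=q\rho$, $s=\sin2\pi t$ and $f=f_{\eta,t}$, and work on the strip $|\Im x|\le\varepsilon$. The mean of $\phi$ on each horizontal circle is real. By unique ergodicity, $\Im\phi_k=o(k)$ uniformly, and so $\|A_k\|\le Ce^{\varepsilon k/2}$ by (\ref{Ak}). Replacing $\alpha$ by $p/q$ changes each factor of $A_q$ by $O(|\Delta|)$. Expanding the product, we see that $A_q$ changes by at most
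\[
\sum_{j\ge1}\binom qj(C|\Delta|)^jC^{j+1}e^{\varepsilon q/2}\le C|\Delta|e^{\varepsilon q}.
\]
Next, put
\[
\psi(x)=\sum_{j=0}^{q-1}\phi(x+j/q)-t=q\sum_{j\neq0}\hat\phi(jq)\,e(jqx).
\]
Then $|\psi|\le Cqe^{-2\pi\varepsilon q}$ and $\phi_q=t+\psi+O(q|\Delta|)$. By (\ref{Ak}),
\[
\operatorname{tr}A_q(x)=2\cos2\pi(t+\psi(x))+O(q|\Delta|).
\]
Lemma \ref{ch} and the definition of $f$ now give constants $c,c'$ with
\begin{align*}
\cos2\pi(t+\psi(x))&=c-\eta\cos2\pi qx+O(|\Delta|e^{\varepsilon q}),\\
\cos2\pi(t+f(qx))&=c'-\eta\cos2\pi qx.
\end{align*}
On our strip, $\psi(x)$ and $f(qx)$ are exponentially small in $q$, the latter by Lemma \ref{lf}, whereas $|s|\ge1/q$. Subtracting the two equations gives, uniformly,
\[
2\pi s\,\big(\psi(x)-f(qx)\big)=(1+o(1))\big(c'-c+O(|\Delta|e^{\varepsilon q})\big).
\]
The left side has mean zero, so $c'-c=O(|\Delta|e^{\varepsilon q})$. Thus $|\psi(x)-f(qx)|\le Cq|\Delta|e^{\varepsilon q}$ on the strip. For $k=jq\ne0$ it follows that
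\begin{equation}\label{key}
|\hat\phi(k)-\hat f(j)/q|\le C|\Delta|e^{\varepsilon q-2\pi\varepsilon|k|}\le C|\Delta|e^{-\varepsilon|k|}.
\end{equation}
We also have $|\hat f(j)|\le e^{-2\pi\varepsilon|k|}$ and
\[
(e(k\alpha)-1)\hat\Phi_n(k)=\frac{\hat f(j)}q\cdot\frac{e(j\Delta)-1}{2\pi ij\Delta}=\frac{\hat f(j)}q\big(1+O(|j\Delta|)\big).
\]
Put $U(k)=\hat\phi(k)/(e(k\alpha)-1)$ for $k\neq0$. By (\ref{key}) and (\ref{cf}),
\begin{equation}\label{key2}
|U(k)-\hat\Phi_n(k)|\le Ce^{-\varepsilon|k|}\qquad\text{if } n\in\cN',\ \ q_n\mid k,\ \ 0<|k|<q_{n+1}.
\end{equation}

Three further sums converge.

First, $U(k)$ is absolutely summable over the $k$ not covered by (\ref{key2}). To see this, let $q_n\le|k|<q_{n+1}$. If $n\notin\cN'$, then $\|k\alpha\|\ge\frac12e^{-\varepsilon|k|}$. If $q_n\nmid k$, then $\|k\alpha\|\ge1/(4|k|)$. This follows by comparison with $kp_n/q_n$ when $|k|\le q_{n+1}/2$, and from (\ref{cf}) otherwise.

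Second, $|\hat\Phi_n(k)|\le q_{n+1}e^{-2\pi\varepsilon|k|}$, so $\sum_{n\in\cN'}\sum_{|k|\ge q_{n+1}}|\hat\Phi_n(k)|<\infty$.

Third, for large $n\in\cN'\setminus\cN$, Lemma \ref{lf} gives $\sum_k|\hat\Phi_n(k)|\le C\eta_n^{9/10}q_{n+1}\le C\eta_n^{2/5}$, which is summable in $n$.

Together with (\ref{key2}), these show that
\[
\hat u(k)=U(k)-\sum_{n\in\cN,\ n\ge n_0}\hat\Phi_n(k),\qquad k\neq0,
\]
is absolutely summable. The function $u$ with these coefficients satisfies the stated identity, as one sees by comparing Fourier coefficients.
\end{proof}

\begin{remark}
To prove localization it is enough to bound the resonant coefficients $\hat\phi(jq_n)$ from above. Estimate (\ref{key}) gives their values, with an error that contains the small divisor $\Delta_n$ as a factor. For this reason the argument needs no relation between $\lambda$ and $\beta$, and no information on the width $\varepsilon$.
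\end{remark}

\medskip\noindent\textbf{Step 3:} The spectral type of $W_\phi$.

\begin{lemma}\label{step3}
If $m$ is the spectral measure of $W_\phi$ at a unit vector, then $m^\#\sim\nu_\rho^\#$.
\end{lemma}
\begin{proof}
Let $X$ be invariant. By Lemma \ref{pure}, $m(X)$ is $0$ or $1$ and does not depend on the vector. By Theorem \ref{step2}, $m(X)=m'(X)$, where $m'$ is the spectral measure of
\[
W'=W_{\rho+\sum_{n\ge n_0}\chi_n}
\]
at the constant function $1$. Since $\Delta_n\in\alpha\Z$ modulo one, $\nu_\rho(X)=\nu'(X)$ for $\nu'=\delta_\rho*\conv_{n\ge n_0}\nu_{n,\rho}$. By Kolmogorov's zero--one law this number is also $0$ or $1$. So it suffices to show that $\dist(m',\nu')<1$ for large $n_0$.

Put $G_n=\prod_{n_0\le l\le n}e(\Phi_l)$ and $W_n=\overline{G_n}\,W_\rho\,G_n$. Then $W_n\to W'$ in norm. The spectral measure of $W_n$ at $1$ is
\begin{equation}\label{Wn}
\sum_k|\hat G_n(k)|^2\,\delta_{\rho+k\alpha}.
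\end{equation}
Let
\[
G_n^\circ(x)=\prod_{n_0\le l\le n}\ \sum_{|j|\le K_l}a_l(j,q_l\rho)\,e(jq_lx).
\]
By (\ref{a1}), $\|G_n-G_n^\circ\|_\infty\le\prod_{l\ge n_0}(1+\eta_l)-1$. By (\ref{lac}), the integers $\sum_lj_lq_l$ with $|j_l|\le K_l$ are distinct. Hence, if $G_n$ is replaced by $G_n^\circ$ in (\ref{Wn}), we obtain exactly the part of $\delta_\rho*\conv_{n_0\le l\le n}\nu_{l,\rho}$ on which all $|j_l|\le K_l$. The remaining part has mass at most $\sum_{l\ge n_0}\eta_l$.

The distance from (\ref{Wn}) to this finite convolution is therefore at most $C\sum_{l\ge n_0}\eta_l$, uniformly in $n$. Passing to weak limits gives the same bound for $\dist(m',\nu')$.
\end{proof}

Theorem \ref{fixedE} follows from Lemmas \ref{step1} and \ref{step3} and from (\ref{sym}).

\section{The proof of Theorem \ref{precise}}
It remains to pass from a fixed energy to a fixed phase. On the torus of pairs $(\theta,\rho)\in\T^2$, consider
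\[
P=\nu_\rho^\#(d\theta)\,d\rho,\qquad Q=\sigma_\theta^\#(d\rho)\,d\theta.
\]
We show that $P\sim Q$. If $\cN$ is finite, both are equivalent to the sum of the length measures on the circles $\theta=\rho+k\alpha$. So assume that $\cN$ is infinite.

For $k\in\Z$ and $n_0\in\cN$, we define two laws for a pair satisfying
\begin{equation}\label{link}
\theta=\rho+k\alpha+\sum_{n\ge n_0}j_n\Delta_n .
\end{equation}
Under $P_{k,n_0}$, the point $\rho$ is uniform and the digits are those of $\nu_\rho$. Under $Q_{k,n_0}$, the point $\theta$ is uniform and the digits are those of $\sigma_\theta$. For each $n_0$,
\begin{equation}\label{PQ}
P\sim\sum_k2^{-|k|}P_{k,n_0},\qquad Q\sim\sum_k2^{-|k|}Q_{k,n_0}.
\end{equation}

\begin{lemma}\label{close}
If $|k|\le q_{n_0}/2$, then $\dist(P_{k,n_0},Q_{k,n_0})\le C\eta_{n_0}^{1/20}$.
\end{lemma}
\begin{proof}
By weak convergence, it suffices to prove this with the sum in (\ref{link}) stopped at an arbitrary $n_1$. For fixed digits, $\rho\mapsto\theta$ is a translation. So both laws come from densities in the variables $(\rho,(j_n))$, with respect to Lebesgue measure times counting measure. Call them $p$ and $\tilde p$.

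Put
\[
\omega_n(j,\rho)=\int_{|v|\le|h_n|}|\partial_ta_n(j,q_n\rho+v)|\,dv .
\]
For $n$-regular $\rho$, (\ref{a1}) gives $\sum_j\omega_n(j,\rho)^2\le C\eta_n^{9/5}$. Consider the event that for all $n_0\le n\le n_1$,
\begin{equation}\label{event}
|\sin2\pi q_n\rho|\ge3\eta_n^{1/20},\qquad|j_n|\le K_n,\qquad\omega_n(j_n,\rho)<\eta_n^{2/5}|a_n(j_n,q_n\rho)|.
\end{equation}
Under $p$, the first condition fails with probability at most $C\eta_n^{1/20}$. Given a $\rho$ that satisfies it, the second fails with probability at most $\eta_n$, and the third with probability at most $\eta_n^{-4/5}\sum_j\omega_n(j,\rho)^2\le C\eta_n$. So the event has probability at least $1-C\eta_{n_0}^{1/20}$.

On this event, multiply (\ref{link}) by $q_n$ and use $q_n\Delta_l\equiv q_l\Delta_n$ modulo one. We get
\[
q_n\theta-j_nh_n\equiv q_n\rho+v_n,\qquad v_n=\Big(k+\sum_{n_0\le l<n}j_lq_l\Big)\Delta_n+q_n\sum_{n<l\le n_1}j_l\Delta_l .
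\]
By (\ref{lac}), $|v_n|\le|h_n|$. Hence $\theta$ is $n$-regular, and by (\ref{event})
\[
|a_n(j_n,q_n\theta-j_nh_n)|\ge(1-\eta_n^{2/5})\,|a_n(j_n,q_n\rho)|>0 .
\]
In particular $Z_n(\theta)>0$. By (\ref{Z}),
\[
\frac{\tilde p}p=\prod_{n_0\le n\le n_1}\frac{a_n(j_n,q_n\theta-j_nh_n)^2}{Z_n(\theta)\,a_n(j_n,q_n\rho)^2}\ge1-C\eta_{n_0}^{2/5}
\]
on the event. Since $p$ and $\tilde p$ are probability densities, the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{precise}.}
Suppose $Q(X)=0$. By (\ref{PQ}) and Lemma \ref{close}, $P_{k',n}(X)\le C\eta_n^{1/20}$ whenever $n\in\cN$ and $|k'|\le q_n/2$. Fix $k$ and $n_0$. Under $P_{k,n_0}$, condition on $\rho$ and on the integer $k'=k+\sum_{n_0\le l<n}j_lq_l$. This gives
\[
P_{k,n_0}(X)\le C(q_n+1)\eta_n^{1/20}+\operatorname{Prob}(|k'|>q_n/2).
\]
The first term tends to zero as $n\to\infty$. So does the second, by (\ref{lac}), because almost surely $|j_l|\le K_l$ for all large $l$. Thus $P(X)=0$. The same argument applies with $P$ and $Q$ exchanged, so $P\sim Q$.

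By (\ref{dis}) and Theorem \ref{fixedE}, the image of $d\theta\,\mu_\theta(dE)$ under $(\theta,E)\mapsto(\theta,\rho(E))$ is equivalent to the image of $P$ under $(\theta,\rho)\mapsto(\theta,\|\rho\|)$. It is therefore equivalent to the image of $Q$. Equivalent measures have equivalent fibers over a.e.\ $\theta$, and the theorem follows. \qed

\begin{corollary}\label{bessel}
If $\lambda>e^{\beta/2}$, the infinite convolution in (\ref{formula}) may be replaced by that of the measures $\sum_jJ_j(r_n)^2\delta_{j\Delta_n}$ over all $n\ge1$, with $r_n$ given by (\ref{r}).
\end{corollary}
\begin{proof}
Let $\theta\notin\mathscr R$ be irrational and $n\in\cN$ large. Put $t=q\theta$ and $R=q(1+|r|)\le K$. By hypothesis, $\eta^2/|h|$ is exponentially small in $q$. The numbers $J_j(r)$ are the Fourier coefficients of $e^{ir\sin2\pi y}$, so (\ref{S}) gives
\[
\|a(\cdot,t)-J_\cdot(r)\|_{\ell^2}\le Cq^3\eta^2/|h|.
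\]
For $|j|\le R$ we have $|a(j,t-jh)-a(j,t)|\le\int_{|v|\le R|h|}|\partial_ta(j,t+v)|\,dv$. By (\ref{a1}), the $\ell^2$ norm of the right side is at most $CRq^2\eta\le Cq^4(\eta+\eta^2/|h|)$. Also $\sum_jj^2J_j(r)^2=r^2/2$, so $\sum_{|j|>R}J_j(r)^2\le q^{-2}$. With (\ref{Z}), these bounds show that the two laws of the $n$th digit are at distance $O(q_n^{-2})$.

For large $n\notin\cN$ we have $1-J_0(r_n)^2\le r_n^2/2\le\eta_n$. All these errors are summable, so the two digit sequences can be coupled to agree almost surely for large $n$. Since $J_{-j}^2=J_j^2$, the two convolutions then agree on invariant sets.
\end{proof}

\begin{remark}
If $\lambda>e^\beta$, then $r_n$ decays exponentially, and almost surely only finitely many digits are nonzero. We recover from Corollary \ref{bessel} the pure point spectrum obtained in \cite{AYZ}.
\end{remark}

\section{The proof of Theorem \ref{rigid}}
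When $r_n$ is large, the $n$th digit is spread over about $|r_n|$ values. One might expect a small translation to leave its law almost unchanged. This does not happen, because the weights oscillate. We begin by describing them.

Let $\theta\notin\mathscr R$, and let $n\to\infty$ in $\cN$. For $|t-q\theta|\le3\eta^{1/4}$, define $F_t$ by $2\pi S_{\eta,t}(y)/h=rF_t(2\pi y)$, with $r=r_n$ as in (\ref{r}). Then
\[
a(j,t)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(rF_t(\xi)-j\xi)}\,d\xi .
\]
The function $F_t$ is odd. By (\ref{S}), uniformly in $t$ and on a fixed complex strip,
\begin{equation}\label{F}
F_t(\xi)=\sin\xi+o(1),\qquad hr\,\partial_tF_t(\xi)=o(1).
\end{equation}

Suppose that $|r|\to\infty$ along a subsequence. Replacing $j$ by $-j$ and $h$ by $-h$ if necessary, we assume $r>0$. Fix $\varepsilon>0$. For real $|j|\le(1-\varepsilon)r$, the equation $rF_t'(\xi)=j$ has exactly two solutions $\pm\xi(j,t)$ in $(-\pi,\pi)$. They are nondegenerate, and $\xi(j,t)=\arccos(j/r)+o(1)$. Put
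\[
\Lambda(j,t)=rF_t(\xi(j,t))-j\,\xi(j,t).
\]
Differentiating and using (\ref{F}), we get
\begin{equation}\label{der}
\partial_j\Lambda=-\xi,\qquad h\,\partial_t\Lambda=o(1),\qquad \partial_j\xi=-\frac{1+o(1)}{\sqrt{r^2-j^2}},\qquad h\,\partial_t\xi=o(1/r).
\end{equation}
For integer $j$ in this range, stationary phase gives, uniformly,
\[
a(j,t)=\Big(\frac2{\pi r|F_t''(\xi)|}\Big)^{1/2}\cos\Big(\Lambda-\frac\pi4\Big)+o(r^{-1/2}).
\]
Therefore
\begin{equation}\label{sp}
a(j,t)^2=\frac{1+\sin2\Lambda(j,t)+o(1)}{\pi\sqrt{r^2-j^2}}.
\end{equation}

\begin{lemma}\label{limit}
Let $\theta\notin\mathscr R$. Then $Z_n(\theta)\to1$ as $n\to\infty$ in $\cN$. Let $j_n$ be the $n$th digit of $\sigma_\theta$. Along a subsequence with $r_n\to r_*\in\R$, the law of $j_n$ converges in $\ell^1$ to $J_j(r_*)^2$. Along a subsequence with $|r_n|\to\infty$, the law of $j_n/r_n$ converges weakly to the arcsine law on $(-1,1)$.
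\end{lemma}
\begin{proof}
Put $t_j=q\theta-jh$. In the first case, (\ref{F}) gives $a(j,t_j)\to J_j(r_*)$ for each $j$.

In the second case, by (\ref{der}), the increments of $\Lambda(j,t_j)$ in $j$ are $-\arccos(j/r)+o(1)$. So the sum of $\sin2\Lambda(j,t_j)$ over a block of fixed length in $|j|\le(1-\varepsilon)r$ is at most $C_\varepsilon+o(1)$ in modulus, with $C_\varepsilon$ independent of the length. By (\ref{sp}), the measures $\sum_ja(j,t_j)^2\delta_{j/r}$ converge vaguely on $(-1,1)$ to $dx/(\pi\sqrt{1-x^2})$.

In both cases the limit has mass one, so all the assertions follow from (\ref{Z}).
\end{proof}

\noindent\textbf{Proof of Theorem \ref{rigid}.}
Let $\Theta_\lambda$ be the set of $\theta\notin\mathscr R$ for which the conclusion of Theorem \ref{precise} holds. Take $\lambda'\ge\lambda$, $\theta\in\Theta_\lambda$ and $\theta'\in\Theta_{\lambda'}$. Primes will denote objects attached to $(\lambda',\theta')$. Suppose that $(N_\lambda)_*\mu_{\lambda,\theta}$ and $(N_{\lambda'})_*\mu_{\lambda',\theta'}$ are not mutually singular. In case (i), this follows if $\mu_{\lambda,\theta}$ and $\mu_{\lambda,\theta'}$ are not mutually singular.

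Every large index that is resonant for $\lambda'$ belongs to $\cN$, and $K_n'\le K_n$. After dropping finitely many factors, we may index the digits $j_n'$ by $\cN$, with $j_n'=0$ at the unused indices. By (\ref{sym}), after replacing $\theta'$ by $-\theta'$ if necessary, there is $k\in\Z$ such that the laws of
\[
\theta-\sum_nj_n\Delta_n\qquad\text{and}\qquad\theta'+k\alpha-\sum_nj'_n\Delta_n
\]
are not mutually singular. In particular these variables have a common value, so
\begin{equation}\label{diff}
\theta-\theta'=k\alpha+\sum_nd_n\Delta_n\quad\text{in }\T,\qquad d_n\in\Z,\quad|d_n|\le2K_n .
\end{equation}
The map $(j_n)\mapsto\sum j_n\Delta_n\in\T$ is injective on sequences with $|j_n|\le3K_n$. Indeed, the difference of two such sums has modulus less than one, and by (\ref{lac}) its first nonzero term dominates the rest. Hence the product laws of $(j_n)$ and $(j'_n+d_n)$ are not mutually singular. If $\cN$ is infinite, Kakutani's theorem \cite{Ka} gives
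\begin{equation}\label{kak}
\sum_j\big|\operatorname{Prob}(j_n=j)-\operatorname{Prob}(j'_n+d_n=j)\big|\longrightarrow0 .
\end{equation}

\emph{Proof of (ii).} Since $\lambda<e^\beta$, we have $|r_n|\to\infty$ along a subsequence of $\cN$. Since $\lambda'>\lambda$ and $\theta'\notin\mathscr R$, also $r_n'/r_n\to0$. By Lemma \ref{limit}, along this subsequence $j'_n/r_n\to0$ in probability, while $j_n/r_n$ tends in law to the arcsine distribution. This contradicts (\ref{kak}).

\emph{Proof of (i).} Now $\lambda'=\lambda$. If only finitely many $d_n$ are nonzero, then $\theta-\theta'\in\alpha\Z$ by (\ref{diff}), as required. Suppose instead that $d=d_n\ne0$ along a subsequence. Multiplying (\ref{diff}) by $q_n$, as in the proof of Lemma \ref{close}, gives for large $n$
\begin{equation}\label{align}
q\theta'-(j-d)h\equiv t_j+O(|h|),\qquad t_j=q\theta-jh .
\end{equation}
In particular $\|q\theta-q\theta'\|\le3\eta^{1/4}$, and so $r'/r\to1$.

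If $r\to r_*\in\R$ along a further subsequence, then by (\ref{kak}) and Lemma \ref{limit} the probability vector $J_j(r_*)^2$ is a limit in $\ell^1$ of its own nontrivial translates. This is impossible.

So we may assume $r\to\infty$. Comparing the two arcsine limits in (\ref{kak}) gives $d/r\to0$. For real $j\in I=[r/4,r/2]$, put
\[
D(j)=\Lambda(j-d,t_j)-\Lambda(j,t_j),\qquad L(j)=\Lambda(j-d,t_j)+\Lambda(j,t_j).
\]
By (\ref{der}), the error in (\ref{align}) changes $\Lambda$ by $o(1)$. So (\ref{sp}) and (\ref{kak}) give
\begin{equation}\label{osc}
\frac1r\sum_{j\in I\cap\Z}|\cos L(j)|\,|\sin D(j)|\longrightarrow0 .
\end{equation}
Since $D(j)=\int_{j-d}^j\xi(v,t_j)\,dv$, (\ref{der}) also gives
\begin{equation}\label{Dprime}
D'(j)=-\frac{(1+o(1))\,d}{\sqrt{r^2-j^2}},\qquad L'(j)=-2\arccos(j/r)+o(1).
\end{equation}
Thus $D'\to0$ uniformly on $I$, while $L(j+1)-L(j)$ stays away from $\pi\Z$. Of any two consecutive integers in $I$, at least one therefore has $|\cos L(j)|$ bounded below by an absolute positive constant. It follows from (\ref{osc}) that $r^{-1}\int_I|\sin D(j)|\,dj\to0$.

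On the other hand, by (\ref{Dprime}), $D$ is monotone on $I$, $|D'|\le2|d|/r$, and the interval $D(I)$ has length at least $|d|/5\ge1/5$. Hence
\[
\frac1r\int_I|\sin D(j)|\,dj\ge\frac1{2|d|}\int_{D(I)}|\sin v|\,dv\ge c
\]
for an absolute constant $c>0$. This contradiction proves (i), apart from the converse in its last sentence. That converse holds because shifts and the reflection of $\Z$ conjugate $H_\theta$ to $H_{\pm\theta+k\alpha}$. \qed

\end{document}
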